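\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Which Banach spaces have an Auerbach basis?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An Auerbach basis is the counterpart of an orthonormal basis for Birkhoff orthogonality. Let $E$ be a separable Banach space in which $l^{p}$ is finitely representable for some $p\ne2$. We prove that if $E$ is uniformly convex and uniformly smooth, then it has an Auerbach basis with respect to its given norm. Consequently, for $1<p<\infty$, all subspaces and quotients of $l^{p}$ and all Bergman and Sobolev spaces of exponent $p$ have Auerbach bases. If $E$ is only uniformly G\^ateaux smooth, it still has a fundamental Auerbach system. Some condition on the norm is needed: every separable Banach space containing $c_{0}$ has an equivalent strictly convex norm with no such system.

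MSC2020 46B15, 46B20, 46B07, 46E15
\end{abstract}

\section{Introduction}

A vector $x$ of a normed space is \emph{Birkhoff orthogonal} to a vector $y$, written $x\vdash y$, if $\|x\|\le\|x+ty\|$ for all scalars $t$. In \cite{bil} Bilokopytov applied this relation to multiplication operators on a normed space of continuous functions (NSCF), that is, a space of continuous functions whose norm topology is stronger than the compact-open topology. Two points are joined in the \emph{Birkhoff graph} of such a space unless their evaluation functionals are orthogonal in both directions. When no evaluation vanishes, the symbol of a surjective isometric multiplication operator is constant on the components of this graph. A connected graph therefore leaves only scalar operators (see \cite{bil2} for a later approach to this rigidity).

This article is about the opposite extreme, a graph with no edges, which amounts to a complete system of orthogonal coordinates. Isometries can produce such systems. For instance, the Taylor coefficients on the Bergman space of the disk are pairwise orthogonal because rotations are isometries. Do orthogonal coordinates exist when there are no isometries to produce them? This is a classical question.\medskip

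An \emph{Auerbach system} in a Banach space $E$ is a family $(x_{i},f_{i})$ in $E\times E^{*}$ such that $\|x_{i}\|=\|f_{i}\|=1$ and $f_{i}(x_{j})=\delta_{ij}$. It is \emph{fundamental} if the span of the $x_{i}$ is dense. It is an \emph{Auerbach basis} if, in addition, the $f_{i}$ separate the points of $E$. By Auerbach's lemma every finite-dimensional space has an Auerbach basis, and the question whether the same holds for separable spaces goes back to Banach's book \cite{banach}.

Day \cite{day} found an infinite Auerbach system in every infinite-dimensional space. After the work of Davis and Johnson \cite{dj} and of Ovsepian and Pe{\l}czy\'nski \cite{op}, it was shown by Pe{\l}czy\'nski \cite{pel} and Plichko \cite{pli} that the answer is positive if one allows $\|x_{i}\|\|f_{i}\|\le1+\eps$. Vershynin \cite{ver} replaced $\eps$ with any positive sequence $\eps_{i}$ such that $\sum\eps_{i}^{2}=\infty$. Exact Auerbach bases have been constructed in particular spaces (see e.g. \cite{bog}), and there are non-separable spaces without them (see \cite{glt} and \cite{hkr}). A recent account of the problem is given in \cite{tse}.\medskip

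Our main result is an exact existence theorem which assumes no basis, no symmetry and no approximation property, and which does not change the norm. Recall that a Banach space is \emph{near-Hilbert} if it has type $p$ for all $p<2$ and cotype $q$ for all $q>2$. We prove that \emph{every separable, uniformly convex and uniformly smooth Banach space which is not near-Hilbert has an Auerbach basis}.

As in \cite{dj}, \cite{op} and \cite{pel}, a given vector is brought close to the span of the system by adding a small multiple of it to many new vectors whose average is small. This destroys orthogonality, and the new point is that the damage can be repaired exactly. The repair uses the asymmetry of Birkhoff orthogonality in $l^{p}$, $p\ne2$, which allows us to adjust $x\vdash y$ without disturbing $y\vdash x$. The resulting equations are solved with Brouwer's theorem. The use of topology to obtain exact orthogonality goes back to \cite{day}.\medskip

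The article is organized as follows. Section 2 collects facts about smoothness and about copies of $l^{p}_{M}$. Section 3 contains the main result (Theorem \ref{main}) and its applications to function spaces. In Section 4 we vary the norm. On a separable reflexive space which is not near-Hilbert, a generic equivalent norm has an Auerbach basis (Corollary \ref{generic}). On the other hand, the conditions on the norm in Theorem \ref{main} cannot be dropped: every separable space containing $c_{0}$ has an equivalent norm with no fundamental Auerbach system (Theorem \ref{negative}).\medskip

\textbf{Some notations and conventions.} The scalar field $\K$ is either $\R$ or $\C$, and $\overline{\D}=\{t\in\K:|t|\le1\}$. The closed unit ball and the unit sphere of $E$ are $\overline{B}_{E}$ and $S_{E}$. We write $l^{p}_{M}$ for $\K^{M}$ with the $l^{p}$ norm, and $\Ex$ for the expectation.

\section{Preliminaries}

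A \emph{support functional} at $x\in E\setminus\{0\}$ is an $f\in S_{E^{*}}$ such that $f(x)=\|x\|$. The space $E$ is \emph{smooth} if this functional is always unique. In that case we denote it by $Jx$ and put
$$[x,y]=(Jx)(y).$$
This expression is linear in $y$, and it does not change when $x$ is multiplied by a positive number. It is jointly continuous on $(E\setminus\{0\})\times E$, because $J$ is norm-to-weak* continuous. We have $x\vdash y$ if and only if $[x,y]=0$. Hence, in a smooth space the Auerbach systems are exactly the families $(x_{i},Jx_{i})$ in which the $x_{i}$ are unit vectors and $[x_{i},x_{j}]=0$ for all $i\ne j$. If $v$ is a unit vector of $L^{p}$, $1<p<\infty$, then
\begin{equation}\label{lp}
[v,w]=\int_{\{v\ne0\}}\overline{v}\,|v|^{p-2}w.
\end{equation}

For a finite-dimensional subspace $F\subset E$ and $t>0$ let
$$\rho_{F}(t)=\sup\left\{\|x+h\|+\|x-h\|-2:\ x\in S_{E},\ h\in F,\ \|h\|\le t\right\}.$$
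The space $E$ is \emph{uniformly G\^ateaux smooth} if $\rho_{F}(t)=o(t)$ as $t\to0$, for every such $F$. The usual definition treats one direction $h$ at a time, and it is equivalent to this one by compactness of $S_{F}$. A smooth space is \emph{Fr\'echet smooth} if $J$ is norm-to-norm continuous.

We will call $E$ \emph{regular} if it is reflexive and both $E$ and $E^{*}$ are uniformly G\^ateaux smooth and Fr\'echet smooth. A uniformly convex and uniformly smooth space is regular, since both it and its dual are uniformly smooth (see \cite{dgz} for these notions). If $E$ is regular, then $J:S_{E}\to S_{E^{*}}$ is a homeomorphism whose inverse is the corresponding map of $E^{*}$, and so
\begin{equation}\label{dual}
[Jx,Jy]=[y,x],\qquad x,y\in S_{E}.
\end{equation}

The space $l^{p}$ is \emph{finitely representable} in $E$ if for all $M\in\N$ and $\eps>0$ there is a linear map $T:l^{p}_{M}\to E$ with $(1-\eps)\|v\|\le\|Tv\|\le\|v\|$. We need the following consequences of the Maurey--Pisier theorem \cite{mp} and of Pisier's $K$-convexity theorem \cite{pis} (see also \cite{mau} and \cite{ms}).

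\begin{theorem}\label{mpt}
Let $E$ be a Banach space.
\begin{itemize}
\item[(i)] $E$ fails to be near-Hilbert if and only if $l^{p}$ is finitely representable in $E$ for some $p\in(1,\infty)\setminus\{2\}$.
\item[(ii)] $E$ is near-Hilbert if and only if $E^{*}$ is.
\end{itemize}
\end{theorem}

The exponents $1$ and $\infty$ can be left out of (i) because $l^{3/2}$ is finitely representable in both $l^{1}$ and $l^{\infty}$.

Copies of $l^{p}_{M}$ can be placed symmetrically with respect to a given finite-dimensional subspace. This is a form of the known Ramsey property of the spheres of $l^{p}_{M}$ (see \cite{ors} and \cite{mr}). We include a proof by the concentration method of \cite{ms}, which covers both scalar fields.

\begin{lemma}\label{ramsey}
Let $l^{p}$, $1<p<\infty$, be finitely representable in $E$. Let $F\subset E$ be a finite-dimensional subspace and let $G=l^{p}_{M}$. Then there are linear contractions $T_{k}:G\to E$ such that the limit
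$$\nu(x,v)=\lim_{k\to\infty}\|x+T_{k}v\|$$
exists for all $x\in F$ and $v\in G$, depends only on $x$ and $\|v\|$, and satisfies $\nu(0,v)=\|v\|$.
\end{lemma}
\begin{proof}
Let $A\subset F$ and $V\subset S_{G}$ be finite and let $\eps\in(0,1)$. It is enough to find a linear $T:G\to E$ with $(1-\eps)\|v\|\le\|Tv\|\le\|v\|$ and
\begin{equation}\label{osc}
\big|\|x+Tv\|-\|x+Tv'\|\big|\le6\eps,\qquad x\in A,\ v,v'\in V.
\end{equation}
Indeed, we may then let $A$ and $V$ increase to dense sets and let $\eps\to0$. The functions $\|x+Tv\|$ are $1$-Lipschitz in each variable, so a subsequence of them converges pointwise. The limit does not depend on $v\in S_{G}$, and homogeneity gives the claim.

Let $H_{K}=\sum_{k\le K}1/k$ and $L=MK$, where $K$ is so large that $\log M\le\eps^{p}H_{K}$. Define an isometry $U:G\to l^{p}_{L}$ and a vector $w\in l^{p}_{L}$ by
$$Uv=H_{K}^{-1/p}\big(v_{j}k^{-1/p}\big)_{j\le M,\,k\le K},\qquad w=H_{K}^{-1/p}\big(i^{-1/p}\big)_{i\le L}.$$
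Let $\Pi$ be the compact group of isometries of $l^{p}_{L}$ that permute the coordinates and multiply them by unimodular scalars. If $v\in S_{G}$ and $r>0$, then at most $\sum_{j}|v_{j}|^{p}r^{-p}=r^{-p}$ of the numbers $|v_{j}|k^{-1/p}$ are $\ge r$. Hence, the $i$-th largest of them is at most $i^{-1/p}$, and so $0\le\pi_{v}Uv\le w$ coordinatewise, for some $\pi_{v}\in\Pi$. Therefore,
\begin{equation}\label{orbit}
\|w-\pi_{v}Uv\|^{p}\le\|w\|^{p}-1=\frac{H_{MK}-H_{K}}{H_{K}}\le\eps^{p}.
\end{equation}

Choose $\Lambda>0$ such that $2d^{1/p}\le\eps+\Lambda d$ for $d\in[0,1]$, and an integer $R>|A||V|\Lambda^{2}\eps^{-2}$. Take a linear $W:l^{p}_{LR}\to E$ with $(1-\eps)\|u\|\le\|Wu\|\le\|u\|$. For $\pi=(\pi_{1},\dots,\pi_{R})\in\Pi^{R}$ the map $S_{\pi}u=R^{-1/p}(\pi_{1}u,\dots,\pi_{R}u)$ is an isometry from $l^{p}_{L}$ into $l^{p}_{LR}$. Endow $\Pi^{R}$ with its Haar probability measure.

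Fix $x\in A$ and $v\in V$, and let $\varphi(\pi)=\|x+WS_{\pi}Uv\|$. By \eqref{orbit} and the invariance of the measure, $\Ex\varphi$ is within $\eps$ of the number $\Ex\|x+WS_{\pi}w\|$, which does not depend on $v$. Let $d(\pi,\pi')$ be the proportion of the coordinates in which $\pi$ and $\pi'$ differ. Then $|\varphi(\pi)-\varphi(\pi')|\le2d(\pi,\pi')^{1/p}$. Hence, the function
$$\psi(\pi)=\min_{\pi'}\big(\varphi(\pi')+\Lambda d(\pi,\pi')\big)$$
satisfies $\varphi-\eps\le\psi\le\varphi$. It is continuous, as one sees by minimizing first over a fixed set of coordinates. It changes by at most $\Lambda/R$ when one coordinate is changed, and so by the orthogonality of martingale differences its variance is at most $\Lambda^{2}/R$. By Chebyshev's inequality, $|\varphi-\Ex\varphi|\le2\eps$ outside a set of measure at most $\Lambda^{2}/(R\eps^{2})$. By the choice of $R$, one $\pi$ serves all pairs $(x,v)\in A\times V$, and $T=WS_{\pi}U$ satisfies \eqref{osc}.
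\end{proof}

Next we compute the limiting form of $[\cdot,\cdot]$. It will be important that the bounds in (ii) and (iii) below do not depend on $G$.

\begin{lemma}\label{model}
In the setting of Lemma \ref{ramsey} assume that $E$ is uniformly G\^ateaux smooth. Then there are $g_{x,s}\in\overline{B}_{F^{*}}$ and $\lambda_{x,s}\in[0,1]$, depending continuously on $(x,s)\in F\times(0,\infty)$, with the following properties.
\begin{itemize}
\item[(i)] For $x,y\in F$, $s>0$, $v\in S_{G}$ and $w\in G$ we have
$$\lim_{k\to\infty}[x+sT_{k}v,\ y+T_{k}w]=g_{x,s}(y)+\lambda_{x,s}[v,w],$$
uniformly on compact sets of these variables. Moreover, $\nu(x,sv)\ge s$.
\item[(ii)] $g_{x,s}(x)\ge\|x\|-s$.
\item[(iii)] If $\|x\|\le\sigma$, where $0<\sigma\le\frac12$, then $\|g_{x,1}\|\le\rho_{F}(2\sigma)/(2\sigma)$ and $\lambda_{x,1}\ge\frac12$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $\nu$ is a seminorm on $F\oplus G$ with $\nu(x,v)=\nu(x,-v)=\nu(-x,v)$. Averaging gives $\nu(x,v)\ge\max\{\|x\|,\|v\|\}$, and so $\nu$ is a norm. Passing to the limit in the definition of $\rho_{F}$ we get
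\begin{equation}\label{ug}
\nu(x+h,v)+\nu(x-h,v)-2\le\rho_{F}(t),\quad\text{if }\nu(x,v)=1,\ h\in F,\ \|h\|\le t.
\end{equation}

Let $(g,f)\in F^{*}\oplus G^{*}$ be a support functional of $\nu$ at $(x,sv)$, where $v\in S_{G}$ and $s>0$. Then $\|g\|,\|f\|\le1$. For every $w\in S_{G}$ we have
$$\re\big(g(x)+sf(w)\big)\le\nu(x,sw)=\nu(x,sv)=g(x)+sf(v).$$
Thus, $\re f$ attains its maximum over $S_{G}$ at $v$, and so $f=\lambda Jv$, where $\lambda=\|f\|$. By \eqref{ug} and homogeneity, for $h\in F$ the convex function $t\mapsto\nu(x+th,sv)$ of a real variable is differentiable at $0$. Its derivative has to be $\re g(h)$. Hence, $g$ is determined by $x$ and $s$, and so is $\lambda$, because
\begin{equation}\label{euler}
g(x)+s\lambda=\nu(x,sv).
\end{equation}
Denote them by $g_{x,s}$ and $\lambda_{x,s}$. They are continuous, since the dual ball is compact and the support functional is unique.

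(i): Let $(x_{k},s_{k},v_{k})\to(x,s,v)$. The functionals $(y,w)\mapsto[x_{k}+s_{k}T_{k}v_{k},\,y+T_{k}w]$ on $F\oplus G$ are defined for large $k$ and are bounded. Each of their cluster points is a support functional of $\nu$ at $(x,sv)$, and so they converge to $(g_{x,s},\lambda_{x,s}Jv)$. The same is true along any subsequence, which gives uniform convergence on compact sets.

(ii) follows from \eqref{euler}.

(iii): Fix $v\in S_{G}$. By \eqref{ug} applied at $(0,v)$, we have $1\le\nu(y,v)\le1+\frac12\rho_{F}(2\sigma)$ whenever $\|y\|\le2\sigma$. Hence, for $h\in\overline{B}_{F}$,
$$\sigma\re g_{x,1}(h)\le\nu(x+\sigma h,v)-\nu(x,v)\le\tfrac12\rho_{F}(2\sigma).$$
Finally, $\lambda_{x,1}\ge1-\sigma$ by \eqref{euler}.
\end{proof}

\section{Auerbach bases}

We begin with the feature of $L^{p}$ on which the construction rests. It is the one behind Opial's observation \cite{opial} that the duality map of $L^{p}$ is not weakly continuous.

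\begin{example}\label{skew}
Let $p\in(1,\infty)\setminus\{2\}$. Let $\xi$ take the values $2r$ and $-r$ with probabilities $\frac13$ and $\frac23$, where $r>0$ is such that $\|\xi\|_{p}=1$. Then $\Ex\xi=0$, while
$$\mu=\Ex\,\xi|\xi|^{p-2}=\tfrac13r^{p-1}\left(2^{p-1}-2\right)\ne0.$$
Let $\xi_{1},\dots,\xi_{N}$ be independent copies of $\xi$, and let $\mathbf{1}$ be the constant function. By \eqref{lp},
$$[\xi_{l},\xi_{l'}]=0\quad(l\ne l'),\qquad[\mathbf{1},\xi_{l}]=0,\qquad[\xi_{l},\mathbf{1}]=\mu.$$
Also, the average of the $\xi_{l}$ tends to $0$ in $L^{p}$ as $N\to\infty$, by the law of large numbers. Thus, one unit vector has the same coefficient $\mu$ at all members of an arbitrarily long Auerbach system. In a Hilbert space this is forbidden by Bessel's inequality.\qed
\end{example}

We will use this example to correct errors that follow a simple pattern. The next lemma corrects errors that are very small but otherwise arbitrary.

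\begin{lemma}\label{fine}
Let $p\in(1,\infty)\setminus\{2\}$ and $m\in\N$. For all sufficiently small arrays of scalars $\Delta=(\Delta_{ab})_{a\ne b}$, where $a,b\le m$, there are unit vectors $u_{1}(\Delta),\dots,u_{m}(\Delta)$ in a fixed space $l^{p}_{M}$ such that $[u_{a},u_{b}]=\Delta_{ab}$ for $a\ne b$. They depend continuously on $\Delta$ and have disjoint supports when $\Delta=0$.
\end{lemma}
\begin{proof}
Reserve two coordinates for each ordered pair $(a,b)$ with $a\ne b$. Write $\Delta_{ab}=(2-2^{p-1})r^{p}\zeta$, where $r\ge0$ and $|\zeta|=1$. Both $r$ and $r\zeta$ are continuous functions of $\Delta_{ab}$. On the reserved coordinates put
$$u_{a}=\big(r,\ 2^{1-1/p}r\big),\qquad u_{b}=\big(2r\zeta,\ -2^{1-1/p}r\zeta\big),$$
and let all other vectors vanish there. In formula \eqref{lp} these coordinates contribute $(2-2^{p-1})r^{p}\zeta=\Delta_{ab}$ to $[u_{a},u_{b}]$, and $(2^{p-1}-2^{p-1})r^{p}\overline{\zeta}=0$ to $[u_{b},u_{a}]$. Finally, give each $u_{a}$ one more coordinate of its own, with the positive value that makes $\|u_{a}\|=1$. This is possible when $\Delta$ is small.
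\end{proof}

In the next lemma and in the proof of Proposition \ref{step}, the indices $i,j$ run over $1,\dots,n$, the indices $l,l'$ run over $n+1,\dots,n+N$, and $a,b$ run over both ranges.

\begin{lemma}\label{gram}
For each $p\in(1,\infty)\setminus\{2\}$ there is $C\ge1$ with the following property. For all $n\in\N$ and $\theta>0$ there are $N,M\in\N$, $\kappa\in(0,1/N)$ and unit vectors $v_{1},\dots,v_{n+N}\in l^{p}_{M}$, which depend continuously on scalar parameters
$$|\alpha_{i}|\le1/C,\qquad|\beta|\le1/C,\qquad|\Delta_{lb}|\le\kappa\quad(b\ne l),$$
and satisfy
$$[v_{i},v_{l}]=0,\qquad[v_{l},v_{i}]=\alpha_{i}+\Delta_{li},\qquad[v_{l},v_{l'}]=\beta+\Delta_{ll'}\quad(l\ne l'),$$
as well as $\left\|\frac1N\sum_{l}v_{l}\right\|\le C|\beta|+\theta$.
\end{lemma}
\begin{proof}
Let $\xi$ and $\mu$ be as in Example \ref{skew}. Since $\xi$ does not vanish, the function
$$\Psi(z)=z\,\|\xi+z\|_{p}^{-p}\ \Ex\left(\overline{(\xi+z)}\,|\xi+z|^{p-2}\right)$$
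is continuously differentiable in the real sense near $0\in\K$, and $\Psi(z)=\mu z+o(|z|)$. By the Inverse Function theorem there are $C\ge\max\{1,3/|\mu|\}$ and a continuous function $z(\beta)$, defined for $|\beta|\le1/C$, such that $\Psi(z(\beta))=3\beta$ and $|z(\beta)|\le\frac12C|\beta|\le\frac12$. The constant $C$ depends only on $p$.

Realize $N$ independent copies $\xi_{l}$ of $\xi$ on a finite probability space $\Omega$. In $L^{p}(\Omega)\oplus_{p}\K$ define two families of unit vectors:
\begin{align*}
u_{i}'&=\left(\tfrac{3\alpha_{i}}{\mu}\mathbf{1},\ \big(1-\big|\tfrac{3\alpha_{i}}{\mu}\big|^{p}\big)^{1/p}\right), & u_{l}'&=(\xi_{l},\,0),\\
u_{i}''&=(0,\,1), & u_{l}''&=\left(\frac{\xi_{l}+z(\beta)}{\|\xi+z(\beta)\|_{p}},\ 0\right).
\end{align*}
By \eqref{lp} and independence, for $l\ne l'$ we have
\begin{align*}
[u_{i}',u_{l}']&=0, & [u_{l}',u_{i}']&=3\alpha_{i}, & [u_{l}',u_{l'}']&=0,\\
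[u_{i}'',u_{l}'']&=0, & [u_{l}'',u_{i}'']&=0, & [u_{l}'',u_{l'}'']&=3\beta.
\end{align*}
Put $\Delta_{ib}=0$ for $b\ne i$, take the vectors $u_{a}(3\Delta)$ from Lemma \ref{fine}, and let
$$v_{a}=3^{-1/p}\big(u_{a}',\,u_{a}'',\,u_{a}(3\Delta)\big).$$
These are unit vectors in the $l^{p}$ sum of the three spaces, which is isometric to some $l^{p}_{M}$. By \eqref{lp}, $[v_{a},v_{b}]$ is the arithmetic mean of the three corresponding values. This gives the required equalities.

Since $\|\xi+z(\beta)\|_{p}\ge\frac12$, we also have
$$\Big\|\frac1N\sum_{l}v_{l}\Big\|\le3\Big\|\frac1N\sum_{l}\xi_{l}\Big\|_{p}+C|\beta|+\Big\|\frac1N\sum_{l}u_{l}(3\Delta)\Big\|.$$
For $\Delta=0$ the last term equals $N^{1/p-1}$. It remains to take $N$ large and then $\kappa$ small.
\end{proof}

Each step of the construction will slightly move the vectors chosen before. We therefore work with families of tuples that still contain an Auerbach system after any small perturbation.

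Let $Q_{n}$ be the set of all arrays $t=(t_{ij})$, where $i,j\le n$, $i\ne j$ and $t_{ij}\in\overline{\D}$. In particular, $Q_{1}$ is a point. We say that an $n\times n$ matrix $A$ is \emph{adapted} to $t\in Q_{n}$ if it is invertible and
\begin{equation}\label{sign}
\re\big(\overline{t_{ij}}A_{ij}\big)>0\quad\text{whenever }i\ne j\text{ and }|t_{ij}|=1.
\end{equation}
The adapted pairs $(t,A)$ form an open subset of $Q_{n}\times\K^{n\times n}$.

Let $E$ be smooth. A \emph{stable family} of length $n$ consists of continuous maps $x_{1},\dots,x_{n}:Q_{n}\to E\setminus\{0\}$ such that the matrix $\big([x_{i}(t),x_{j}(t)]\big)$ is adapted to $t$, for every $t\in Q_{n}$. Dividing the vectors by their norms multiplies the columns of this matrix by positive numbers, and so produces a \emph{normalized} stable family.

\begin{lemma}\label{stable}
Let $(x_{i})_{i\le n}$ be a normalized stable family in a smooth space $E$.
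\begin{itemize}
\item[(i)] There is $t\in Q_{n}$ such that $[x_{i}(t),x_{j}(t)]=0$ for all $i\ne j$.
\item[(ii)] Continuous maps that are uniformly close enough to the $x_{i}$ form a stable family.
\item[(iii)] If $E$ is regular, then the maps $f_{i}(t)=Jx_{i}(t^{\top})$ form a normalized stable family in $E^{*}$. Here $t^{\top}$ is the transposed array.
\end{itemize}
\end{lemma}
\begin{proof}
(i): Let $A_{ij}(t)=[x_{i}(t),x_{j}(t)]$ and let $P$ be the radial retraction of $\K$ onto $\overline{\D}$. By Brouwer's theorem there is $t\in Q_{n}$ with $t_{ij}=P(t_{ij}-A_{ij}(t))$ for all $i\ne j$. If $|t_{ij}-A_{ij}(t)|>1$, then $|t_{ij}|=1$ and $A_{ij}(t)$ is a negative multiple of $t_{ij}$, contrary to \eqref{sign}. Hence, $t_{ij}=t_{ij}-A_{ij}(t)$.

(ii) follows from the compactness of $Q_{n}$ and the continuity of $[\cdot,\cdot]$, while (iii) follows from \eqref{dual}.
\end{proof}

For $m>n$ we regard functions on $Q_{n}$ as functions on $Q_{m}$ that do not depend on the additional coordinates. The following is the key step.

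\begin{proposition}\label{step}
Let $E$ be uniformly G\^ateaux smooth and not near-Hilbert. Let $(x_{i})_{i\le n}$ be a normalized stable family in $E$, let $y\in E$ and let $\eps>0$. Then there is a normalized stable family $(x_{a}')_{a\le m}$, with $m>n$, such that for every $t\in Q_{m}$
$$\max_{i\le n}\|x_{i}'(t)-x_{i}(t)\|<\eps\qquad\text{and}\qquad\dist\big(y,\ \spa\{x_{a}'(t):a\le m\}\big)<\eps.$$
\end{proposition}
\begin{proof}
Using a partition of unity and part (ii) of Lemma \ref{stable}, we may assume that the $x_{i}$ take values in the sphere of a finite-dimensional subspace $F$ that contains $y$. We do not need to normalize the new family, since normalization at most doubles the distance to a unit vector. Let $p$ be given by Theorem \ref{mpt}, and let $C$ be given by Lemma \ref{gram}.\medskip

\emph{Step 1: the constants.} By compactness there is $\eps_{0}>0$ such that, for every $t\in Q_{n}$, each matrix whose entries are within $2\eps_{0}$ of the numbers $[x_{i}(t),x_{j}(t)]$ is adapted to $t$. All these matrices form a compact set, and so their inverses are bounded. Hence, there is $R\ge1$ with the following property. If $g_{1},\dots,g_{n}\in\overline{B}_{F^{*}}$ and $\big(g_{i}(x_{j}(t))\big)$ is one of these matrices, then there is a unique decomposition
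\begin{equation}\label{dec}
y=z+\sum_{j}c_{j}x_{j}(t),\qquad g_{1}(z)=\dots=g_{n}(z)=0,
\end{equation}
and it satisfies $\|z\|\le R$ and $\sum_{j}|c_{j}|\le R$.

Since $F$ is smooth and finite-dimensional, we can choose $s\in(0,1)$ such that $s\le\eps_{0}$, $4Rs\le\eps$ and
\begin{equation}\label{close}
x\in S_{F},\quad g\in\overline{B}_{F^{*}},\quad\re g(x)\ge1-s\quad\Longrightarrow\quad\big\|g-(Jx)|_{F}\big\|\le\eps_{0}.
\end{equation}
Let $\gamma=s/(2C)$. By uniform G\^ateaux smoothness there is $\delta>0$ such that $R\delta\le\frac12$ and $\rho_{F}(2R\delta)\le2R\delta\gamma$.

Apply Lemma \ref{gram} with $\theta=s\delta$ to get $N$, $M$ and $\kappa$, and put $m=n+N$. Then apply Lemmas \ref{ramsey} and \ref{model} to $F$ and $G=l^{p}_{M}$ to get $T_{k}$, $\nu$ and the functions $g_{\cdot,\cdot}$ and $\lambda_{\cdot,\cdot}$.\medskip

\emph{Step 2: the vectors.} Everything defined in this step is a continuous function of $t\in Q_{m}$, and we omit the argument. Let $g_{i}=g_{x_{i},s}$. By part (ii) of Lemma \ref{model} and \eqref{close},
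\begin{equation}\label{old}
\big|g_{i}(x_{j})-[x_{i},x_{j}]\big|\le\eps_{0}.
\end{equation}
Hence, \eqref{dec} defines $z$ and the $c_{j}$. There are also unique $e_{1},\dots,e_{n}\in\spa\{x_{1},\dots,x_{n}\}$ that are biorthogonal to $g_{1},\dots,g_{n}$.

Let $g=g_{\delta z,1}$ and $\lambda=\lambda_{\delta z,1}$. Part (iii) of Lemma \ref{model} with $\sigma=R\delta$ gives $\|g\|\le\gamma$ and $\lambda\ge\frac12$. Put
$$\alpha_{i}=-\frac{g(x_{i})}{s\lambda},\qquad\beta=-\frac{\delta g(z)}{\lambda},\qquad\Delta_{lb}=\kappa t_{lb}.$$
Then $|\alpha_{i}|\le2\gamma/s=1/C$ and $|\beta|\le2\gamma R\delta=sR\delta/C\le1/C$. Let $v_{a}\in S_{G}$ be the vectors that Lemma \ref{gram} assigns to these parameters. For $\eta\ge0$ and $k\in\N$ define
$$z_{l}=\delta z+\eta\sum_{i}t_{il}e_{i},\qquad x_{i}'=x_{i}+sT_{k}v_{i},\qquad x_{l}'=z_{l}+T_{k}v_{l}.$$
We will take $\eta>0$ small and then $k$ large.\medskip

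\emph{Step 3: the approximation.} Clearly, $\|x_{i}'-x_{i}\|\le s<\eps$. By \eqref{dec},
$$\sum_{j}c_{j}x_{j}'+\frac{1}{N\delta}\sum_{l}x_{l}'-y=s\sum_{j}c_{j}T_{k}v_{j}+\frac1\delta T_{k}\Big(\frac1N\sum_{l}v_{l}\Big)+\frac{\eta}{N\delta}\sum_{i,l}t_{il}e_{i}.$$
The norm of the right-hand side is at most
$$Rs+\frac{C|\beta|+\theta}{\delta}+\frac{\eta}{\delta}\sum_{i}\|e_{i}\|\le3Rs+\frac{\eta}{\delta}\sum_{i}\|e_{i}\|.$$
If $\eta$ is small, this is less than $\eps$ for all $t$ and $k$.\medskip

\emph{Step 4: stability.} Fix $\eta$. By part (i) of Lemma \ref{model}, the vectors $x_{a}'$ do not vanish when $k$ is large, and the matrix $\big([x_{a}',x_{b}']\big)$ converges as $k\to\infty$, uniformly on $Q_{m}$. Its limit $A=A(t,\eta)$ has the entries
\begin{align*}
A_{ij}&=g_{i}(x_{j})+s\lambda_{x_{i},s}[v_{i},v_{j}],\\
A_{il}&=g_{i}(z_{l})=\eta t_{il},\\
A_{li}&=g_{z_{l},1}(x_{i})+s\lambda_{z_{l},1}(\alpha_{i}+\kappa t_{li}),\\
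A_{ll'}&=g_{z_{l},1}(z_{l'})+\lambda_{z_{l},1}(\beta+\kappa t_{ll'})\qquad(l\ne l'),\\
A_{ll}&=\nu(z_{l},v_{l})\ge1.
\end{align*}
These are continuous in $(t,\eta)$. By \eqref{old} and the inequality $s\le\eps_{0}$, the block $(A_{ij})$ is invertible and satisfies \eqref{sign}, whatever $\eta$ is.

For $\eta=0$ we have $z_{l}=\delta z$, and the choice of $\alpha_{i}$ and $\beta$ gives
$$A_{il}=0,\qquad A_{li}=s\lambda\kappa t_{li},\qquad A_{ll'}=\lambda\kappa t_{ll'}.$$
Thus, $A(t,0)$ satisfies \eqref{sign} in its last $N$ rows. It is also invertible, because it is block triangular and its second diagonal block is strictly diagonally dominant, as $\kappa<1/N$. By compactness both properties persist for small $\eta>0$. For such $\eta$ the remaining entries $A_{il}=\eta t_{il}$ satisfy \eqref{sign} as well.

Fix $\eta>0$ small enough for this and for Step 3. Then $A(t,\eta)$ is adapted to $t$ for every $t\in Q_{m}$. By uniform convergence, $(x_{a}')_{a\le m}$ is a stable family for all large $k$.
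\end{proof}

Iterating the proposition gives the main result.

\begin{theorem}\label{main}
Let $E$ be a separable Banach space which is not near-Hilbert.
\begin{itemize}
\item[(i)] If $E$ is uniformly G\^ateaux smooth, then it has a fundamental Auerbach system.
\item[(ii)] If $E$ is uniformly convex and uniformly smooth, or more generally regular, then it has an Auerbach basis.
\end{itemize}
\end{theorem}
\begin{proof}
(i): Take a sequence $(y_{k})_{k\in\N}$ that has every vector of $E$ as a cluster point. We construct normalized stable families $x^{k}=(x^{k}_{i})_{i\le n_{k}}$ and numbers $\eps_{k}>0$. Start with $n_{0}=1$, an arbitrary unit vector, and $\eps_{0}=1$.

Given $x^{k-1}$, Proposition \ref{step} provides $x^{k}$ such that $n_{k}>n_{k-1}$, $\|x^{k}_{i}(t)-x^{k-1}_{i}(t)\|<\eps_{k-1}$ for $i\le n_{k-1}$, and the range of $x^{k}$ lies in the open set
$$U_{k}=\left\{(u_{i})\in(S_{E})^{n_{k}}:\ \dist\big(y_{k},\spa\{u_{i}\}\big)<1/k\right\}.$$
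This range is compact. Choose $\eps_{k}\le\eps_{k-1}/2$ such that every tuple of unit vectors which is coordinatewise within $2\eps_{k}$ of a point of the range belongs to $U_{k}$.

View all the $x^{k}_{i}$ as functions on the compact metrizable space $Q$ of infinite arrays $(t_{ij})_{i\ne j}$ with entries in $\overline{\D}$. For each $i$ they converge uniformly to a continuous map $x_{i}:Q\to S_{E}$, and $\|x_{i}(t)-x_{i}^{k}(t)\|\le2\eps_{k}$ for $i\le n_{k}$. Hence, $(x_{i}(t))_{i\le n_{k}}\in U_{k}$ for all $k$. It follows that the span of the vectors $x_{i}(t)$ is dense in $E$, for every $t\in Q$.

By part (i) of Lemma \ref{stable} there are $t^{k}\in Q$ with $[x^{k}_{i}(t^{k}),x^{k}_{j}(t^{k})]=0$ for all distinct $i,j\le n_{k}$. A subsequence of $(t^{k})$ converges to some $t\in Q$, and along it $x^{k}_{i}(t^{k})\to x_{i}(t)$. Therefore, $[x_{i}(t),x_{j}(t)]=0$ for all $i\ne j$, and $(x_{i}(t),Jx_{i}(t))_{i\in\N}$ is a fundamental Auerbach system.\medskip

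(ii): The space $E^{*}$ is separable and regular, and by Theorem \ref{mpt} it is not near-Hilbert. Let $(x_{i})$ be a normalized stable family in $E$, and let $h\in E^{*}$ and $\eps>0$. Transfer the family to $E^{*}$ by part (iii) of Lemma \ref{stable}, apply Proposition \ref{step} there to $h$ with a small $\eps'\le\eps$, and transfer the result back. The map $J^{-1}$ is continuous and the ranges of the maps $Jx_{i}$ are compact. Hence, if $\eps'$ is small enough, we get a longer normalized stable family $(x_{a}')$ in $E$ such that
$$\|x_{i}'(t)-x_{i}(t)\|<\eps\qquad\text{and}\qquad\dist\big(h,\spa\{Jx_{a}'(t)\}\big)<\eps.$$
The last inequality is an open condition on the tuple $(x_{a}'(t))$, since $J$ is continuous.

Take a sequence $(h_{k})$ that has every element of $E^{*}$ as a cluster point. In the construction from (i), after the step that treats $y_{k}$, insert a step of this kind that approximates $h_{k}$ within $1/k$. The rest of the argument does not change. We obtain a fundamental Auerbach system whose functionals span a dense subspace of $E^{*}$, and so separate the points of $E$.
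\end{proof}

\begin{remark}
The exclusion of $p=2$ is essential for this method. In a Hilbert space $[u,v]=\overline{[v,u]}$ for unit vectors, and so Lemmas \ref{fine} and \ref{gram} both fail. Theorem \ref{main} asserts nothing about near-Hilbert spaces.\qed
\end{remark}

\begin{corollary}\label{examples}
Let $1<p<\infty$. Each of the following spaces has an Auerbach basis with respect to its natural norm:
\begin{itemize}
\item[(i)] every closed subspace and every quotient of $l^{p}$;
\item[(ii)] every separable complete NSCF whose norm is the norm of some $L^{p}(\mu)$, for example the Bergman space $A^{p}(\Omega)$ of an arbitrary domain $\Omega\subset\C^{d}$;
\item[(iii)] the Sobolev space $W^{k,p}(\Omega)$ of an arbitrary nonempty open set $\Omega\subset\R^{d}$, with $\|f\|^{p}=\sum_{|\alpha|\le k}\|\partial^{\alpha}f\|_{p}^{p}$;
\item[(iv)] if $p>2$, every closed subspace of $L^{p}[0,1]$ that is not isomorphic to a Hilbert space.
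\end{itemize}
\end{corollary}
\begin{proof}
We may assume that $p\ne2$ and that the space is infinite-dimensional. Closed subspaces of $L^{p}$ are uniformly convex and uniformly smooth, so for them we only have to check that $l^{p}$ is finitely representable.

In (ii), take a normalized weakly null sequence $(f_{k})$. It tends to $0$ pointwise, and so $\|f+tf_{k}\|^{p}\to\|f\|^{p}+|t|^{p}$ by the Brezis--Lieb lemma \cite{bl}. The convergence is uniform on compact sets of pairs $(f,t)$, and induction produces almost isometric copies of $l^{p}_{M}$.

Subspaces of $l^{p}$ are a special case of (ii). Quotients of $l^{p}$ are duals of subspaces of $l^{p/(p-1)}$, and the functionals of an Auerbach basis of a reflexive space form an Auerbach basis of its dual. In (iii), use functions with disjoint supports. In (iv), the space contains $l^{p}$ by the Kadec--Pe{\l}czy\'nski theorem \cite{kp}, and so it is not near-Hilbert.
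\end{proof}

Part (i) includes the subspaces of $l^{p}$ without the approximation property (see \cite{sza}), which have no Schauder basis. We can also return to the question about Birkhoff graphs.

\begin{corollary}
Let $E$ be a separable regular Banach space which is not near-Hilbert. Then $E$ is isometric to a NSCF $\mathbf{F}$ over the discrete space $\N$ whose Birkhoff graph has no edges. Moreover, the finitely supported functions form a dense subspace of $\mathbf{F}$, and $\|f\|_{\infty}\le\|f\|\le\|f\|_{1}$ for all $f\in\mathbf{F}$.
\end{corollary}
\begin{proof}
Let $(x_{i},f_{i})$ be an Auerbach basis, and identify $x\in E$ with the function $i\mapsto f_{i}(x)$. The point evaluations are the $f_{i}$, and $\|f_{i}+tf_{j}\|\ge|(f_{i}+tf_{j})(x_{i})|=1$ for $i\ne j$. The other assertions follow from the definition of an Auerbach basis.
\end{proof}

\section{More on the choice of the norm}

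Being near-Hilbert is an isomorphic property, whereas the other hypotheses of Theorem \ref{main} depend on the norm. Let $\mathcal{N}$ be the set of all equivalent norms on $E$, with the topology of uniform convergence on $\overline{B}_{E}$. It is a Baire space. The method of Fabian, Zaj\'{\i}\v{c}ek and Zizler \cite{fzz} shows that on a separable reflexive space most norms are regular.

\begin{corollary}\label{generic}
Let $E$ be a separable reflexive space which is not near-Hilbert. Then the norms that admit an Auerbach basis form a residual subset of $\mathcal{N}$.
\end{corollary}
\begin{proof}
For $q\in\mathcal{N}$ let $D_{q}(x,y)=2q(x)^{2}+2q(y)^{2}-q(x+y)^{2}\ge0$. Let $r_{0}\in\mathcal{N}$ be locally uniformly rotund, let $(h_{k})$ be dense in $S_{E^{*}}$, and put $r^{2}=r_{0}^{2}+\sum_{k}2^{-k}|h_{k}|^{2}$. The norm $r$ is both locally uniformly rotund and weakly uniformly rotund (see \cite[Chapter II]{dgz}).

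Let $\mathcal{O}_{j}$ be the open set of all $q\in\mathcal{N}$ such that $\sup_{\overline{B}_{E}}|q^{2}-q_{0}^{2}-r^{2}/j|<j^{-2}$ for some $q_{0}\in\mathcal{N}$. Each union $\bigcup_{j\ge k}\mathcal{O}_{j}$ is dense, so the norms that belong to infinitely many $\mathcal{O}_{j}$ form a residual set. If $q\in\mathcal{O}_{j}$, then $D_{r}\le jD_{q}+8/j$ on $\overline{B}_{E}\times\overline{B}_{E}$. Hence, for $q$ in this residual set, $D_{q}\to0$ along a bounded sequence of pairs implies $D_{r}\to0$. Thus, $q$ inherits both rotundity properties from $r$.

By \v{S}mulian's criteria \cite[Chapter II]{dgz} and reflexivity, the dual of such a norm is Fr\'echet smooth and uniformly G\^ateaux smooth. The same argument applies to $E^{*}$, and passing to the dual norm is a homeomorphism between the two spaces of norms. Therefore, the regular norms form a residual set, and Theorem \ref{main} applies to each of them.
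\end{proof}

We conclude by showing that the conditions on the norm cannot be omitted from Theorem \ref{main}. A separable space that contains $c_{0}$ is not near-Hilbert, and so each of its uniformly G\^ateaux smooth norms admits a fundamental Auerbach system. The norm below is of the type introduced by Read \cite{read}. The way its support functionals are separated comes from the work of Rmoutil \cite{rmo} and of Kadets, L\'opez, Mart\'{\i}n and Werner \cite{klmw} on norm-attaining functionals. What we add is that a corner of the norm along a hyperplane forces almost all vectors of a fundamental Auerbach system into that hyperplane.

\begin{theorem}\label{negative}
Let $E$ be a separable Banach space that contains an isomorphic copy of $c_{0}$. Then $E$ has an equivalent strictly convex norm with respect to which no Auerbach system is fundamental. In particular, this norm admits no Auerbach basis.
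\end{theorem}
\begin{proof}
By Sobczyk's theorem we may assume that $E=Z\oplus_{\infty}c_{0}$, so that $E^{*}=Z^{*}\oplus_{1}l^{1}$. Denote both of these norms by $\|\cdot\|_{0}$. Let $(e_{k})$ be the standard basis of $c_{0}$, and let $h\in E^{*}$ be its first coordinate functional. Let $\mathcal{D}$ be the linear space of all $f\in E^{*}$ such that $f(e_{k})=0$ for all large $k$. If $\phi$ is a support functional of $\|\cdot\|_{0}$ at $x=(z,v)\ne0$, then $\phi(e_{k})\ne0$ implies $|v_{k}|=\|x\|_{0}$. Hence, $\phi\in\mathcal{D}$.

Take a sequence $(g_{n})$ in the dual unit ball that has every point of this ball as a weak* cluster point. The numbers $b_{k}=\sum_{n}2^{-n}|g_{n}(e_{k})|$ are summable, so there are $a_{k}>0$ with $\sum_{k}a_{k}\le1$ and $b_{k}/a_{k}\to0$. Partition $\N$ into infinite sets $I_{n}$, $n\in\N$. Let $\psi_{n}\in l^{1}$ have the coordinates $a_{k}$ for $k\in I_{n}$ and $0$ elsewhere, and put $h_{n}=g_{n}+\psi_{n}$. Then $\|h_{n}\|_{0}\le2$, and $(h_{n})$ has the same weak* cluster points as $(g_{n})$. We claim that
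\begin{equation}\label{indep}
(s_{n})\in l^{\infty},\quad\sum_{n}2^{-n}s_{n}h_{n}\in\mathcal{D}\quad\Longrightarrow\quad s_{n}=0\text{ for all }n.
\end{equation}
Indeed, fix $n$ and evaluate the sum at $e_{k}$ for large $k\in I_{n}$. This gives $2^{-n}|s_{n}|a_{k}\le b_{k}\sup_{m}|s_{m}|$, and it remains to let $k\to\infty$.

Define an equivalent norm by
$$\|x\|=\|x\|_{0}+4|h(x)|+\sum_{n}2^{-n}|h_{n}(x)|.$$
It is strictly convex, because for linearly independent $x,y$ there is $n$ such that $|h_{n}(x+y)|<|h_{n}(x)|+|h_{n}(y)|$. Its dual unit ball is the set of all functionals
$$f=\phi+4\sigma h+\sum_{n}2^{-n}\sigma_{n}h_{n},\qquad\|\phi\|_{0}\le1,\quad\sigma,\sigma_{n}\in\overline{\D}.$$
Indeed, this set is convex, balanced and weak* compact, and the supremum of $|f(x)|$ over it is $\|x\|$. If such an $f$ is a support functional at $x$, then
\begin{equation}\label{supp}
\phi(x)=\|x\|_{0},\qquad\sigma h(x)=|h(x)|,\qquad\sigma_{n}h_{n}(x)=|h_{n}(x)|.
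\end{equation}
In particular, $\phi\in\mathcal{D}$. Also, if $h(x)\ne0$, then $|\sigma|=1$, and so $|f(e_{1})|\ge4-1-2=1$.

Assume that $(x_{j},f_{j})$ is a fundamental Auerbach system for this norm. Approximating $e_{1}$ by a finite linear combination of the $x_{j}$, we see that $|f_{j}(e_{1})|<1$ for all but finitely many $j$. Hence, the set $I=\{j:h(x_{j})\ne0\}$ is finite. It is nonempty, since $h\ne0$. We have
$$h=\sum_{j\in I}h(x_{j})f_{j},$$
because both sides agree on every vector of the system.

Represent each $f_{j}$, $j\in I$, as above, with coefficients $\sigma_{jn}$, and let $s_{n}=\sum_{j\in I}h(x_{j})\sigma_{jn}$. The last identity shows that $\sum_{n}2^{-n}s_{n}h_{n}\in\mathcal{D}$, and so all $s_{n}$ vanish by \eqref{indep}. However, $h$ is a weak* cluster point of $(h_{n})$, so there is $n$ such that $\re\big(h(x_{j})\overline{h_{n}(x_{j})}\big)>0$ for all $j\in I$. By \eqref{supp}, $\sigma_{jn}=\overline{h_{n}(x_{j})}/|h_{n}(x_{j})|$ for these $j$. Therefore, $\re s_{n}>0$, which is a contradiction.
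\end{proof}

\begin{remark}
This argument needs the norm-attaining functionals to span a small subspace, and so it does not apply to reflexive spaces. We do not know whether the word ``regular'' in Theorem \ref{main} can be replaced with ``reflexive''. In particular, does every equivalent norm on $l^{p}$, $p\in(1,\infty)\setminus\{2\}$, admit an Auerbach basis?\qed
\end{remark}

\end{document}
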